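\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\hm}{\mathsf{w}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Boundary regularity in ergodic media and free boundary problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the large-scale Lipschitz estimate at the boundary of $C^{1,\alpha}$ domains for symmetric elliptic systems whose coefficients are only stationary and ergodic. Earlier boundary estimates of this kind require a rate of homogenization.

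The main step is to find a half-space solution with exactly linear growth. Following an idea of Ros-Oton and Weidner for nonlocal equations, we obtain it from minimizers of a one-phase free boundary problem, posed here for the expected energy.

The same mechanism has a deterministic consequence. For every symmetric elliptic system with bounded measurable coefficients, almost every translate of a Lipschitz domain satisfies a Rellich estimate. In the scalar case its elliptic measure is equivalent to surface measure and has an $L^2$ density.
\end{abstract}

\maketitle

\section{Introduction}

Elliptic operators in divergence form
\begin{equation}\label{eq:L}
Lu=-\dv\big(A(x)\nabla u\big),\qquad u:\R^n\to\R^m,\quad n\ge2,\ m\ge1,
\end{equation}
with measurable coefficients $A(x):\R^{m\times n}\to\R^{m\times n}$ such that
\begin{equation}\label{eq:A}
A(x)=A(x)^T,\qquad \lambda|\xi|^2\le A(x)\xi:\xi\le\Lambda|\xi|^2,\qquad \lambda>0,
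\end{equation}
are the basic model for heterogeneous media. Their solutions are in general far from Lipschitz. However, Avellaneda and Lin \cite{AvLi87} discovered that for periodic $A$ they satisfy Lipschitz estimates on scales larger than the period. This large-scale regularity has since been extended to almost periodic and random media, see \cite{ArSh16}, \cite{ArSm16}, \cite{AKM19}, \cite{GNO20}.

The natural setting for random media is the following. A probability space $(\Xi,\cF,\PP)$ carries a measurable, measure preserving action $(\tau_x)_{x\in\R^n}$, and
\begin{equation}\label{eq:stat}
A(x,\omega)=\mathbf A(\tau_x\omega).
\end{equation}
Such a field is called \emph{stationary}. It is \emph{ergodic} if all invariant events are trivial. These two assumptions suffice for homogenization \cite{JKO94}. They also suffice for the \emph{interior} Lipschitz estimate and the Liouville theorem in $\R^n$, as shown by Gloria, Neukamm, and Otto \cite{GNO20}; see also \cite{BDKY15}.

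At the boundary, all results that we know of need more. Lipschitz estimates were proved for periodic coefficients in \cite{AvLi87}, and for almost periodic ones under a Dini-type rate in \cite{ArSh16}. For random coefficients the closest result is due to Fischer and Raithel \cite{FiRa17}. They develop the regularity theory in a half-space, provided that the sublinear growth of the correctors satisfies a summability condition over dyadic scales. Finer estimates hold under strong mixing assumptions \cite{AKM19}, \cite{BFJR24}. The recent boundary theory for nonlocal homogenization \cite{KNW26} is also quantitative.

The ergodic theorem comes with no rate. These works therefore leave open whether the boundary Lipschitz estimate holds in the same generality as the interior one. Our first result shows that for symmetric coefficients it does.

\begin{theorem}\label{thm:Lip}
Let $A$ be stationary and ergodic, and satisfy \eqref{eq:A}. Let $\Omega$ be a $C^{1,\alpha}$ domain with $0\in\partial\Omega$. There is a random variable $r_*$ with $1\le r_*<\infty$ such that the following holds almost surely. If $\eps>0$, $f\in L^\infty(B_1)$, and $u$ is a weak solution of
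\begin{equation}\label{eq:PDE}
\left\{\begin{array}{rcll}
-\dv\big(A(x/\eps)\nabla u\big)&=&f&\text{in }B_1\cap\Omega,\\
u&=&0&\text{in }B_1\setminus\Omega,
\end{array}\right.
\end{equation}
then
\[
\Big(\fint_{B_r}|\nabla u|^2\Big)^{1/2}\le C\big(\|u\|_{L^2(B_1)}+\|f\|_{L^\infty(B_1)}\big)\qquad\text{for all }\ \eps r_*\le r\le\tfrac12 .
\]
The constant $C$ depends only on $n,m,\lambda,\Lambda,\Omega$, and $r_*$ depends on $\Omega$ only through the normal at $0$.
\end{theorem}

The result appears to be new even for scalar equations in a half-space.

\begin{remark}
Symmetry is essential to our proofs. The results of \cite{FiRa17} allow non-symmetric coefficients, and we do not remove the rate in that case. We treat only the Dirichlet problem.
\end{remark}

\subsection{Elliptic measure in Lipschitz domains}

Let $m=1$, let $\Omega$ be a bounded Lipschitz domain with surface measure $\sigma$, and fix $p\in\Omega$. We write $\hm_A$ for the elliptic measure of $L$ in $\Omega$ with pole $p$.

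For the Laplacian, Dahlberg \cite{Dah77} proved that $\hm_A$ and $\sigma$ are mutually absolutely continuous, with density in $L^2$. This fails for general $A$, even continuous ones \cite{CFK81}, \cite{MoMo81}. Positive results assume some structure in the direction transversal to the boundary. Examples are independence of that variable \cite{JeKe81}, square Dini or Carleson conditions \cite{FJK84}, \cite{KePi01}, and periodicity together with regularity on small scales \cite{KeSh11a}.

We show that the counterexamples need an exceptional position of the boundary. Set $A_z=A(\cdot+z)$. Replacing $A$ by $A_z$ amounts to translating $\Omega$ by $z$.

\begin{theorem}\label{thm:Dahlberg}
Let $m=1$, and let $A$ be any measurable field satisfying \eqref{eq:A}. For almost every $z\in\R^n$, the measures $\hm_{A_z}$ and $\sigma$ are mutually absolutely continuous, and
\[
\int_{B_1}\Big\|\frac{d\hm_{A_z}}{d\sigma}\Big\|_{L^2(\partial\Omega)}^2\,dz\le C(n,\lambda,\Lambda,\Omega,p).
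\]
If $A$ is stationary, then $\hm_A$ and $\sigma$ are almost surely mutually absolutely continuous, and $\E\|d\hm_A/d\sigma\|^2_{L^2(\partial\Omega)}\le C$.
\end{theorem}

The bound comes from a Rellich estimate that also holds for systems. Put $\Sigma_h=\{x\in\Omega:\dist(x,\partial\Omega)<h\}$ and fix $\rho>0$. For $0<h\le\rho/2$, let $\cR_h(A)$ be the best constant in
\[
\frac1h\int_{\Sigma_h}|\nabla u|^2\le\cR_h(A)\int_{\Sigma_\rho}|u|^2,
\]
among all $u\in H^1_0(\Omega;\R^m)$ with $Lu=0$ in $\Sigma_\rho$.

\begin{theorem}\label{thm:Rellich}
Let $m\ge1$, and let $A$ be any measurable field satisfying \eqref{eq:A}. For all $h\in(0,\rho/2]$ and $T>0$,
\[
\int_{B_1}\cR_h(A_z)\,dz\le C,\qquad \Big|\Big\{z\in B_1:\sup_{h}\cR_h(A_z)>T\Big\}\Big|\le\frac CT,
\]
where $C$ depends only on $n,m,\lambda,\Lambda,\Omega,\rho$. If $A$ is stationary, then $\E\,\cR_h(A)\le C$ and $\PP(\sup_h\cR_h(A)>T)\le C/T$.
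\end{theorem}

In particular, these bounds hold for $A(\cdot/\eps)$ uniformly in $\eps$. In periodic homogenization, uniform Rellich estimates are due to Kenig and Shen \cite{KeSh11b}, \cite{She17}. The works cited in this subsection obtain stronger, scale invariant conclusions from their structural assumptions, and we do not claim those.

Symmetry cannot be dropped from the $L^2$ bound. There are non-symmetric planar coefficients, independent of $x_2$, for which the Poisson kernel of the upper half-plane is not locally in $L^2$ \cite{KKPT00}.

\subsection{Half-space solutions}

For constant coefficients, boundary regularity is measured against the solutions $(x\cdot e)_+q$ with $q\in\R^m$. Theorem \ref{thm:Lip} needs their counterpart in the random medium. We denote by $I$ the $m\times m$ identity matrix, and let $L$ act on matrices column by column.

\begin{theorem}\label{thm:half}
Let $A$ be stationary and ergodic, and satisfy \eqref{eq:A}. Let $e\in\mathbb S^{n-1}$. Almost surely, there is a unique $b\in H^1_{\rm loc}(\R^n;\R^{m\times m})$ such that
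\begin{equation}\label{eq:half}
Lb=0\ \text{ in }\{x\cdot e>0\},\qquad b=0\ \text{ in }\{x\cdot e\le0\},
\end{equation}
and
\begin{equation}\label{eq:asym}
\lim_{R\to\infty}\frac1{R^2}\fint_{B_R}\big|b-(x\cdot e)_+I\big|^2=0 .
\end{equation}
It satisfies $\E\fint_{B_r}|\nabla b|^2\le C(n,m,\lambda,\Lambda)$ for all $r>0$.

Moreover, almost surely, every $\R^m$-valued solution $u$ of \eqref{eq:half} with $\fint_{B_R}|u|^2=O(R^{4-\delta})$ for some $\delta>0$ has the form $u=bq$ with $q\in\R^m$.
\end{theorem}

The difficulty is the exact order of growth. By homogenization, the slope of a solution changes by a factor $1+o(1)$ from one dyadic scale to the next. This gives growth $R^{1+o(1)}$. A rate serves to make the infinite product of these factors converge.

Ros-Oton and Weidner \cite{RoWe24} met a similar difficulty for nonlocal operators with inhomogeneous kernels, where the equation on the half-line does not prescribe a growth rate; see \cite{GrRo26} for later developments. Their idea is to let the boundary move, and to minimize the energy plus a volume term. This one-phase problem, unlike the equation, fixes the size of the solution near its free boundary.

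We use this idea, with invariance in law in place of translation invariance. The steps are as follows.
\begin{itemize}
\item[(i)] Minimize a one-phase functional built from the \emph{expected} energy, among random functions with a flat, deterministic free boundary.
\item[(ii)] Prove an optimal growth estimate and a non-degeneracy estimate for the minimizer, both in the mean.
\item[(iii)] Normalize the minimizers and let the volume coefficient tend to zero. This produces $b$.
\item[(iv)] Apply the ergodic theorem to the flux of $b$ through the boundary, which determines the slope of $b$ at infinity.
\end{itemize}

\subsection{A one-phase problem for the expected energy}

Take $e=e_n$ and $Q=(0,1)^{n-1}$. We consider the following version of the Alt--Caffarelli functional \cite{AlCa81}:
\begin{equation}\label{eq:OP}
\cI_M(u,\ell)=\E\int_{Q\times\R}A\nabla u:\nabla u\,dx+M\ell,\qquad M>0 .
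\end{equation}
Here $\ell>0$ is free. The function $u$ is stationary in the tangential variables, with $u=0$ in $\{x_n\le0\}$ and $u=I$ in $\{x_n\ge\ell\}$.

\begin{theorem}\label{thm:OP}
Let $A$ be stationary and satisfy \eqref{eq:A}. Then $\cI_M$ has a minimizer $(u,\ell)$, and $cM^{-1/2}\le\ell\le CM^{-1/2}$ with $c,C>0$ depending only on $m,\lambda,\Lambda$. Almost surely $Lu=0$ in $\{0<x_n<\ell\}$, and
\begin{equation}\label{eq:OPgrowth}
\E\int_{Q\times(0,h)}A\nabla u:\nabla u\,dx\le4Mh\qquad\text{for all }h>0 .
\end{equation}
If $\ell\ge1$, the mean flux $J(u)$ defined in \eqref{eq:J} satisfies, almost surely,
\begin{equation}\label{eq:OPnondeg}
J(u)q\cdot q\ge\lambda\ell^{-1}|q|^2\qquad\text{for all }q\in\R^m .
\end{equation}
\end{theorem}

The usual proof of optimal growth for one-phase problems relies on interior estimates, which we do not have in the mean. We use instead that, by stationarity, moving either face of the strip releases the same expected energy.

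\subsection{Strategy of the proofs in general domains}

Theorem \ref{thm:Lip} is proved together with the following expansion.

\begin{theorem}\label{thm:exp}
In the setting of Theorem \ref{thm:Lip}, let $b$ be the half-space solution for the inner normal $e$ at $0$. There is $q\in\R^m$ such that
\[
\Big(\fint_{B_r}\big|u-\eps b(\cdot/\eps)q\big|^2\Big)^{1/2}\le Cr^{1+\kappa}\big(\|u\|_{L^2(B_1)}+\|f\|_{L^\infty(B_1)}\big)
\]
for $\eps r_*\le r\le\frac12$. The exponent $\kappa>0$ depends only on $n,m,\lambda,\Lambda,\alpha$.
\end{theorem}

Once $b$ is available, the proof follows known lines. We use the compactness method of \cite{AvLi87}, with the excess measured against true solutions as in \cite{GNO20}, \cite{FiRa17}. Meyers' estimate lets us replace the boundary by its tangent plane, in the spirit of \cite{Zhu21}.

For Theorem \ref{thm:Rellich} we move the boundary again. The energy released by a displacement controls the solution near the boundary, a principle that goes back to Hadamard's formula and is close to the method of \cite{Sav98}. To control all solutions at once, we replace the energy by the trace of a power of the Green operator. We pass from eigenfunctions to local solutions by finite speed of propagation, as in \cite{CGT82}.

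\subsection{Organization of the paper}

Section \ref{sec:prelim} collects the known results that we use. Section \ref{sec:OP} treats the one-phase problem and proves Theorem \ref{thm:OP}. The half-space solution is constructed in Section \ref{sec:half}. Section \ref{sec:Lip} contains the proofs of Theorems \ref{thm:half}, \ref{thm:Lip}, and \ref{thm:exp}, and Section \ref{sec:Rellich} those of Theorems \ref{thm:Rellich} and \ref{thm:Dahlberg}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and weak solutions}

The assumptions on $A$ are preserved by rotations. We therefore take $e=e_n$, and write $x=(x',x_n)$ and $H=\{x_n>0\}$. We set $|\xi|_A^2=A\xi:\xi$, summed over columns for matrix-valued functions, and
\[
\|u\|_r=\frac1r\Big(\fint_{B_r}|u|^2\Big)^{1/2}.
\]

Let $\Omega$ be open and $B$ a ball. A weak solution of $Lu=f$ in $\Omega\cap B$, with $u=0$ in $B\setminus\Omega$, is a function $u\in H^1(B)$ such that $\eta u\in H^1_0(\Omega\cap B)$ for all $\eta\in C_c^\infty(B)$, and which satisfies the equation against $H^1_0(\Omega\cap B)$. When $f=0$ we write $u\in\cS(\Omega,B)$.

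We use three standard estimates, see \cite{Gia83}. The first is Caccioppoli's inequality,
\[
\Big(\fint_{B_{r/2}}|\nabla u|^2\Big)^{1/2}\le C\big(\|u\|_r+r\|f\|_{L^\infty}\big).
\]
The second is Meyers' estimate. If $\Omega$ is the supergraph of a $1$-Lipschitz function, then
\begin{equation}\label{eq:Meyers}
\|\nabla u\|_{L^{p_0}(B_{3/4})}\le C\big(\|u\|_1+\|f\|_{L^\infty}\big)
\end{equation}
for some $p_0=p_0(n,m,\lambda,\Lambda)>2$. The third concerns constant coefficients. In that case every $v\in\cS(H,B_r)$ satisfies, with $q=\partial_nv(0^+)$,
\begin{equation}\label{eq:const}
\|v-x_n^+q\|_s\le C\,\frac sr\,\|v\|_r\qquad\text{for }0<s\le r/2 .
\end{equation}

Solutions of Dirichlet problems with fixed data depend continuously on $A$, for the $L^1_{\rm loc}$ topology on fields satisfying \eqref{eq:A}. Translations and dilations act continuously on these fields. Hence the best constants considered below are suprema of continuous functions of $A$, and are Borel measurable. Likewise, $\hm_A$ is weakly continuous in $A$.

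\subsection{Homogenization and the ergodic theorem}

Let $A$ be stationary and ergodic. The homogenization theorem \cite{JKO94}, \cite{GNO20} provides a constant, deterministic $\bar A$ satisfying \eqref{eq:A}, and an event of probability one on which the following holds. If $U$ is bounded and open, $r_k\to\infty$, $v_k\rightharpoonup v$ in $H^1(U)$, and $\dv(A(r_k\cdot)\nabla v_k)=0$ in $U$, then
\begin{equation}\label{eq:hom}
A(r_k\cdot)\nabla v_k\rightharpoonup\bar A\nabla v\qquad\text{in }L^2(U).
\end{equation}
We define the positive definite matrix $\bar a$ by $\bar aq=\big(\bar A(q\otimes e_n)\big)e_n$.

A random function $F$ is \emph{tangentially stationary} if, for every $y\in\R^{n-1}\times\{0\}$, we have $F(\cdot+y,\omega)=F(\cdot,\tau_y\omega)$ almost surely. The tangential action need not be ergodic. We denote by $\cF'$ its $\sigma$-algebra of invariant events.

Let $F$ be tangentially stationary on $\R^{n-1}$, with $\E\int_Q|F|^2<\infty$. The multiparameter ergodic theorem \cite[Chapter 6]{Kre85} gives, almost surely and for all $\varphi\in C_c^1(\R^{n-1})$,
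\begin{equation}\label{eq:erg}
\lim_{R\to\infty}R^{1-n}\int F(x')\varphi(x'/R)\,dx'=\E\Big[\int_QF\,\Big|\,\cF'\Big]\int\varphi .
\end{equation}

\subsection{Elliptic measure}

Let $m=1$, and let $G$ be the Green function with pole $p$ of a bounded Lipschitz domain $\Omega$, extended by zero. We write $\Delta_r(x)=B_r(x)\cap\partial\Omega$. We need the following facts from \cite{CFMS81}, \cite[Chapter 1]{Ken94}; see also \cite{KKPT00} for $n=2$.

If $\varphi$ is Lipschitz and vanishes near $p$, then
\begin{equation}\label{eq:Riesz}
\int\varphi\,d\hm_A=-\int_\Omega A\nabla G\cdot\nabla\varphi .
\end{equation}
For $\rho=\frac12\dist(p,\partial\Omega)$, $x\in\partial\Omega$, and $r\le r_1(\Omega,p)$,
\begin{equation}\label{eq:CFMS}
\|G\|_{L^2(\Sigma_\rho)}\le C,\qquad 0<\sup_{B_{5r}(x)}G\le Cr^{2-n}\hm_A(\Delta_r(x)).
\end{equation}
The constant depends only on $n,\lambda,\Lambda,\Omega,p$.

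\section{One-phase free boundary problem}\label{sec:OP}

Here we prove Theorem \ref{thm:OP}. In this section $A$ is only assumed to be stationary.

\subsection{Existence and basic properties of minimizers}

Let $\cX$ be the space of tangentially stationary random functions $u\in H^1_{\rm loc}(\R^n;\R^{m\times m})$ such that $\E\|u\|^2_{H^1(Q\times U)}<\infty$ for every bounded interval $U$. We set
\[
\cE_U(u)=\E\int_{Q\times U}|\nabla u|_A^2,\qquad \cE=\cE_\R .
\]
For $s<t$, let $\cX(s,t)$ consist of those $u\in\cX$ with $u=0$ in $\{x_n\le s\}$ and $u=I$ in $\{x_n\ge t\}$. The functional \eqref{eq:OP} is defined for $u\in\cX(0,\ell)$.

\begin{lemma}\label{lem:strip}
The energy $\cE$ has a unique minimizer $u_{s,t}$ in $\cX(s,t)$. Moreover:
\begin{itemize}
\item[(i)] Almost surely, $Lu_{s,t}=0$ in $\{s<x_n<t\}$.
\item[(ii)] For $h>0$, the number $\cE_{(s,s+h)}(u_{s,t})$ depends only on $t-s$ and $h$. In particular $\cE(u_{s,t})=\Phi(t-s)$ for a function $\Phi$, and
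\[
m\lambda/\ell\le\Phi(\ell)\le m\Lambda/\ell .
\]
\item[(iii)] If $(s,t)\subset(s',t')$, then $\cE(u_{s,t}-u_{s',t'})=\Phi(t-s)-\Phi(t'-s')$.
\end{itemize}
\end{lemma}

\begin{proof}
By tangential stationarity, the mean $H^1$ norm over $Q\times(s,t)$ controls the mean $H^1$ norm over every bounded part of the strip. By Poincar\'e's inequality in $x_n$, the set $\cX(s,t)$ is then a complete affine space for the distance $\cE^{1/2}$. So the minimizer $u=u_{s,t}$ exists and is unique. It satisfies
\begin{equation}\label{eq:EL}
\E\int_{Q\times\R}A\nabla u:\nabla\psi=0
\end{equation}
for every $\psi\in\cX$ vanishing outside the strip. This orthogonality gives (iii), since $\cX(s,t)\subset\cX(s',t')$.

For (i), take $\varphi$ smooth with compact support in the strip, and $\chi\in L^\infty(\Xi)$. The function
\[
\psi(x,\omega)=\int_{\R^{n-1}\times\{0\}}\varphi(x-y)\chi(\tau_y\omega)\,dy
\]
is admissible in \eqref{eq:EL}. After the change of variables $\omega\mapsto\tau_{-y}\omega$, that identity reads $\E[\chi\int_{\R^n}A\nabla u:\nabla\varphi]=0$. Now let $\varphi$ run through a countable dense set.

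For (ii), consider the map $u\mapsto u(x+ae_n,\tau_{-ae_n}\omega)$. It is a bijection from $\cX(s,t)$ to $\cX(s-a,t-a)$. Since $A(x+ae_n,\tau_{-ae_n}\omega)=A(x,\omega)$, it translates the expected energy density. By uniqueness it maps $u_{s,t}$ to $u_{s-a,t-a}$. The upper bound for $\Phi$ follows by testing with $x_nI/\ell$ in the strip, and the lower bound from the Cauchy--Schwarz inequality on vertical lines.
\end{proof}

\begin{lemma}\label{lem:exist}
The function $\Phi(\ell)+M\ell$ attains its minimum on $(0,\infty)$. Every minimum point satisfies $cM^{-1/2}\le\ell\le CM^{-1/2}$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:strip}(iii), $\Phi$ is nonincreasing. If $\ell_k\downarrow\ell$, any weak limit of $u_{0,\ell_k}$ lies in $\cX(0,\ell)$, so $\Phi(\ell)\le\liminf\Phi(\ell_k)$. Thus $\Phi$ is lower semicontinuous. By Lemma \ref{lem:strip}(ii), the function $\Phi(\ell)+M\ell$ tends to infinity at $0$ and at $\infty$, so it has a minimum point. Comparing with the value at $M^{-1/2}$ gives $m\lambda/\ell+M\ell\le(m\Lambda+1)M^{1/2}$.
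\end{proof}

\subsection{Optimal growth}

The next lemma is where minimality with respect to $\ell$ is used.

\begin{lemma}\label{lem:growth}
If $\ell$ minimizes $\Phi(\ell)+M\ell$, then $\cE_{(0,h)}(u_{0,\ell})\le4Mh$ for all $h>0$.
\end{lemma}

\begin{proof}
Minimality gives $\Phi(\ell)-\Phi(\ell+h)\le Mh$. We apply Lemma \ref{lem:strip}(iii) twice, moving first one face of the strip and then the other:
\begin{equation}\label{eq:two}
\cE(u_{-h,\ell}-u_{0,\ell})\le Mh,\qquad \cE(u_{0,\ell+h}-u_{0,\ell})\le Mh .
\end{equation}
The function $u_{0,\ell}$ vanishes for $x_n<0$. Hence Lemma \ref{lem:strip}(ii) and the first inequality give
\[
\cE_{(0,h)}(u_{0,\ell+h})=\cE_{(-h,0)}(u_{-h,\ell})\le Mh .
\]
The claim follows from the second inequality in \eqref{eq:two} and the triangle inequality.
\end{proof}

\subsection{Non-degeneracy}

We express non-degeneracy through the flux, because the flux passes to weak limits. For $u\in\cX$, define a random $m\times m$ matrix $J(u)$ by
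\begin{equation}\label{eq:J}
J(u)q=\E\Big[\int_{Q\times(0,1)}\big(A\nabla(uq)\big)e_n\,dx\ \Big|\ \cF'\Big].
\end{equation}

\begin{lemma}\label{lem:nondeg}
If $\ell\ge1$, then almost surely $J(u_{0,\ell})q\cdot q\ge\lambda|q|^2/\ell$ for all $q\in\R^m$.
\end{lemma}

\begin{proof}
Write $u=u_{0,\ell}$, and let $\chi$ be bounded and $\cF'$-measurable. The function
\[
\psi=\chi\,\big(u-\min\{x_n^+,1\}I\big)qq^T
\]
belongs to $\cX$ and vanishes outside the strip. Since $\chi$ is arbitrary, \eqref{eq:EL} yields
\[
J(u)q\cdot q=\E\Big[\int_{Q\times(0,\ell)}|\nabla(uq)|_A^2\ \Big|\ \cF'\Big].
\]
Along almost every vertical line, $uq$ goes from $0$ to $q$. So the integral is at least $\lambda|q|^2/\ell$. It suffices to apply this for rational $q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:OP}]
Take $\ell$ from Lemma \ref{lem:exist} and $u=u_{0,\ell}$. Then apply Lemmas \ref{lem:strip}, \ref{lem:growth}, and \ref{lem:nondeg}.
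\end{proof}

\section{Construction of half-space solutions}\label{sec:half}

This section proves the existence part of Theorem \ref{thm:half}. From now until the end of Section \ref{sec:Lip}, the field $A$ is stationary and ergodic.

\begin{lemma}\label{lem:b}
There is $b\in\cX$ that solves \eqref{eq:half} almost surely, and satisfies
\[
J(b)=\bar a,\qquad \cE_{(0,h)}(b)\le Ch\quad\text{for all }h>0 .
\]
\end{lemma}

\begin{proof}
Let $(u_k,\ell_k)$ be the minimizer from Theorem \ref{thm:OP} with $M=k^{-2}$, and set $b_k=\ell_ku_k$. Then $\ell_k\to\infty$ and $M\ell_k^2\le C$. For large $k$, \eqref{eq:OPgrowth} and \eqref{eq:OPnondeg} become
\[
\cE_{(0,h)}(b_k)\le Ch,\qquad J(b_k)q\cdot q\ge\lambda|q|^2 .
\]
Since $b_k=0$ outside $H$, a subsequence converges weakly in $L^2(\Xi;H^1(B_R))$ for every $R$. Call the limit $b_\infty$.

Tangential stationarity, the equation, and the boundary condition are closed linear conditions. The two inequalities above are closed convex conditions. So all of them hold for $b_\infty$.

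In particular $J(b_\infty)$ is invertible, and its inverse is $\cF'$-measurable with norm at most $1/\lambda$. The function $b=b_\infty J(b_\infty)^{-1}\bar a$ has the required properties.
\end{proof}

By tangential stationarity, the energy bound implies
\begin{equation}\label{eq:bmean}
\E\fint_{B_r}|\nabla b|^2\le C\qquad\text{for all }r>0 .
\end{equation}
We now turn this estimate in the mean into an almost sure asymptotic formula.

\begin{lemma}\label{lem:blowdown}
Almost surely, $b(R\cdot)/R\to x_n^+I$ in $L^2_{\rm loc}(\R^n)$ as $R\to\infty$.
\end{lemma}

\begin{proof}
Fix a basis vector $q$, and set $u=bq$ and $u_R=u(R\cdot)/R$.

\emph{Step 1: a crude growth bound.} By \eqref{eq:bmean} and Poincar\'e's inequality, $\E\|u\|_R^2\le C$. Hence $\sum_k2^{-k}\|u\|^2_{2^k}<\infty$ almost surely, and so
\begin{equation}\label{eq:crude}
R^{-1/2}\|u\|_R\to0\qquad\text{as }R\to\infty .
\end{equation}

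\emph{Step 2: the flux.} We claim that almost surely, for all $\varphi\in C_c^\infty(\R^n;\R^m)$,
\begin{equation}\label{eq:flux}
\lim_{R\to\infty}\int A(Rx)\nabla u_R:\nabla\varphi\,dx=-\int_{\R^{n-1}}\bar aq\cdot\varphi(x',0)\,dx' .
\end{equation}
Put $\varphi_R=\varphi(\cdot/R)$. The integral on the left equals $R^{1-n}\int_HA\nabla u:\nabla\varphi_R$. Since $\min\{x_n^+,1\}\varphi_R$ is a test function for $u$, we may replace $\varphi_R$ by $(1-x_n)_+\varphi_R$. The integral then equals
\[
-R^{1-n}\int_{\R^{n-1}}\Big(\int_0^1(A\nabla u)e_n\,dx_n\Big)\cdot\varphi(x'/R,0)\,dx'
\]
up to an error bounded by
\[
C_\varphi R^{-n}\int_{|x'|<C_\varphi R}\int_0^1|\nabla u|\,dx_n\,dx' .
\]
Both inner integrals are tangentially stationary and have finite second moments. By \eqref{eq:erg}, the error is $O(1/R)$. The main term converges to the right-hand side of \eqref{eq:flux}, because $J(b)=\bar a$.

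\emph{Step 3: identification of blow-downs.} Fix $\omega$ for which \eqref{eq:hom}, \eqref{eq:crude}, and \eqref{eq:flux} hold. Suppose that $R_k\to\infty$ and $N_k\to N\in[1,\infty]$, and that $v_k=u_{R_k}/N_k$ satisfies
\begin{equation}\label{eq:vk}
\sup_k\sup_{s\ge1}s^{-1/2}\|v_k\|_s<\infty .
\end{equation}
By Caccioppoli's inequality, a subsequence converges weakly in $H^1_{\rm loc}$ and strongly in $L^2_{\rm loc}$. The limit $v$ vanishes outside $H$. By \eqref{eq:hom} and \eqref{eq:flux},
\[
\int\bar A\nabla v:\nabla\varphi=-\frac1N\int_{\R^{n-1}}\bar aq\cdot\varphi(x',0)\,dx'\qquad\text{for all }\varphi\in C_c^\infty(\R^n;\R^m).
\]
In particular, $v$ solves the homogenized system in $H$. Letting $r\to\infty$ in \eqref{eq:const} and using \eqref{eq:vk}, we get $v=x_n^+q'$ for some $q'\in\R^m$. The last display gives $\bar aq'=\bar aq/N$. Therefore $v=x_n^+q/N$.

\emph{Step 4: conclusion.} Suppose that $\|u\|_{T_k}\to\infty$ along a sequence $T_k\to\infty$. By \eqref{eq:crude}, the function $R^{-1/2}\|u\|_R$ attains its maximum over $[T_k,\infty)$ at some point $R_k$. Then
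\[
N_k:=\|u\|_{R_k}\ge\|u\|_{T_k}\to\infty .
\]
Moreover \eqref{eq:vk} holds and $\|v_k\|_1=1$. Step 3 gives $v=0$, which is a contradiction.

Thus $\|u\|_R$ stays bounded as $R\to\infty$. So Step 3 applies with $N_k=1$ to every sequence $R_k\to\infty$, and the lemma follows.
\end{proof}

\section{Lipschitz boundary regularity}\label{sec:Lip}

We now prove the Liouville theorem in the half-space, and then treat $C^{1,\alpha}$ domains.

\subsection{Liouville theorem in the half-space}

\begin{lemma}\label{lem:excess}
Let $\beta\in(0,1)$. There are $\theta=\theta(n,m,\lambda,\Lambda,\beta)\in(0,\frac18)$ and an almost surely finite $r_*\ge1$ such that, for all $r\ge r_*$,
\begin{equation}\label{eq:bnorm}
c|q|\le\|bq\|_r\le C|q|\qquad\text{for all }q\in\R^m,
\end{equation}
with $c,C>0$ depending only on $n$, and
\begin{equation}\label{eq:excess}
\inf_q\|v-bq\|_{\theta r}\le2^{-n-1}\theta^\beta\|v\|_{r/2}\qquad\text{for all }v\in\cS(H,B_{r/2}).
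\end{equation}
\end{lemma}

\begin{proof}
Fix $\omega$ for which \eqref{eq:hom} and Lemma \ref{lem:blowdown} hold. The latter gives \eqref{eq:bnorm} for large $r$.

Suppose that \eqref{eq:excess} fails for radii $r_k\to\infty$ and solutions $v_k$ with $\|v_k\|_{r_k/2}=1$. Along a subsequence, $v_k(r_k\cdot)/r_k$ converges weakly in $H^1(B_{1/4})$ and strongly in $L^2(B_{1/4})$. The limit $\bar v$ vanishes outside $H$, solves the homogenized system in $H\cap B_{1/4}$, and satisfies $\|\bar v\|_{1/4}\le C$.

By \eqref{eq:const}, there is $q$ with $\|\bar v-x_n^+q\|_\theta\le C_1\theta$, where $C_1$ is deterministic. Lemma \ref{lem:blowdown} then gives
\[
\limsup_{k\to\infty}\|v_k-bq\|_{\theta r_k}\le C_1\theta .
\]
This is a contradiction if $\theta$ was chosen with $C_1\theta<2^{-n-1}\theta^\beta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:half}]
Existence and the bound in expectation follow from Lemma \ref{lem:b}, Lemma \ref{lem:blowdown}, and \eqref{eq:bmean}.

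Let $u$ solve \eqref{eq:half} with $\|u\|_R=O(R^{1-\delta/2})$, and choose a rational $\beta\in(0,1)$ with $\beta>1-\delta/2$. Set $X(r)=\min_q\|u-bq\|_r$. Note that $\|w\|_{r/2}\le2^{n+1}\|w\|_r$ for every $w$. Hence \eqref{eq:excess}, applied to $u-bq$, gives $X(\theta r)\le\theta^\beta X(r)$ for $r\ge r_*$. It follows that
\[
X(r)\le\theta^{k\beta}\|u\|_{\theta^{-k}r}\to0\qquad\text{as }k\to\infty .
\]
So $u=bq$ in each ball $B_r$ with $r\ge r_*$, and $q$ is independent of $r$ by \eqref{eq:bnorm}. Applied to the columns of a second solution of \eqref{eq:half}--\eqref{eq:asym}, this also proves uniqueness.
\end{proof}

\subsection{Regularity in $C^{1,\alpha}$ domains}

The next lemma is deterministic. We set $\gamma=\frac12-\frac1{p_0}$, with $p_0$ from \eqref{eq:Meyers}.

\begin{lemma}\label{lem:approx}
Let $\Omega=\{x_n>g(x')\}$, where $g$ is $1$-Lipschitz and $|g|\le\delta r$ for $|x'|\le r$, with $0<\delta\le\frac1{100}$. Let $Lu=f$ in $\Omega\cap B_r$ and $u=0$ in $B_r\setminus\Omega$. Then there is $v\in\cS(H,B_{r/2})$ such that
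\[
\|u-v\|_{r/2}\le C\big(\delta^\gamma\|u\|_r+r\|f\|_{L^\infty}\big).
\]
\end{lemma}

\begin{proof}
By scaling, we take $r=1$. Let $S=B_{3/4}\cap\{|x_n|<2\delta\}$. Since $u=0$ for $x_n\le-\delta$, Poincar\'e's inequality on vertical segments and \eqref{eq:Meyers} give
\begin{equation}\label{eq:S}
\delta^{-1}\|u\|_{L^2(S\cap B_{1/2})}\le C\|\nabla u\|_{L^2(S)}\le C\delta^\gamma\big(\|u\|_1+\|f\|_{L^\infty}\big).
\end{equation}

Let $\zeta(x_n)$ be the piecewise affine function equal to $0$ for $x_n\le\delta$ and to $1$ for $x_n\ge2\delta$. Choose $w\in H^1_0(H\cap B_{1/2})$ so that $v=\zeta u+w$ solves $Lv=0$ in $H\cap B_{1/2}$. We test the equation for $v$ with $w$, and the equation for $u$ with $\zeta w$. This gives
\[
\int|\nabla w|_A^2=-\int f\cdot\zeta w+\int A\nabla u:(w\otimes\nabla\zeta)-\int A(u\otimes\nabla\zeta):\nabla w .
\]
The last two integrands are supported in $S\cap B_{1/2}$, and $\|w\|_{L^2(S)}\le2\delta\|\nabla w\|_{L^2}$. By \eqref{eq:S},
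\[
\|\nabla w\|_{L^2}\le C\big(\delta^\gamma\|u\|_1+\|f\|_{L^\infty}\big).
\]
Since $u-v=(1-\zeta)u-w$, the claim follows from \eqref{eq:S} and Poincar\'e's inequality.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:Lip} and \ref{thm:exp}]
We normalize $\|u\|_{L^2(B_1)}+\|f\|_{L^\infty}\le1$. Let $\theta$ and $r_*$ be given by Lemma \ref{lem:excess} with $\beta=\frac12$, and write $b^\eps=\eps b(\cdot/\eps)$. Choose $r_0\le\frac12$, depending on $\Omega$, so that Lemma \ref{lem:approx} applies with $\delta=Cr^\alpha$ for all $r\le r_0$. If $\eps r_*>r_0$, both theorems follow from Caccioppoli's inequality, with $q=0$.

Otherwise, let $r_k=\theta^kr_0$, and let $K$ be the largest index with $r_K\ge\eps r_*$. For $k\le K$, let $q_k$ attain
\[
X_k=\min_q\|u-b^\eps q\|_{r_k}.
\]
Take $v$ from Lemma \ref{lem:approx} at radius $r_k$, and apply the rescaled form of \eqref{eq:excess} to $v-b^\eps q_k$. With $\kappa=\alpha\gamma<\frac12$, we obtain for $k<K$
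\begin{equation}\label{eq:iter}
X_{k+1}\le\theta^{1/2}X_k+C\|u-v\|_{r_k/2}\le\theta^{1/2}X_k+Cr_k^\kappa\big(\|u\|_{r_k}+1\big).
\end{equation}
By \eqref{eq:bnorm}, we have $|q_0|\le C$ and
\begin{equation}\label{eq:qk}
|q_{k+1}-q_k|\le C(X_k+X_{k+1}).
\end{equation}
Summing \eqref{eq:iter} and \eqref{eq:qk}, we find for $k\le K$
\[
\|u\|_{r_k}\le X_k+C|q_k|\le C+C\sum_{j\le k}X_j\le C+C\sum_{j<k}r_j^\kappa\|u\|_{r_j}.
\]
Since $\sum_jr_j^\kappa\le C$, the discrete Gronwall inequality gives $\|u\|_{r_k}\le C$. Hence $\|u\|_r\le C$ for $\eps r_*\le r\le1$. Theorem \ref{thm:Lip} now follows from Caccioppoli's inequality.

Inserting this bound in \eqref{eq:iter} gives $X_k\le Cr_k^\kappa$. By \eqref{eq:qk}, we also have $|q_K-q_k|\le Cr_k^\kappa$. Therefore $\|u-b^\eps q_K\|_r\le Cr^\kappa$ for $\eps r_*\le r\le\frac12$, which is Theorem \ref{thm:exp}.
\end{proof}

\section{Rellich estimates and elliptic measure}\label{sec:Rellich}

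In this section $A$ is any measurable field satisfying \eqref{eq:A}. We prove Theorems \ref{thm:Rellich} and \ref{thm:Dahlberg}.

\subsection{A spectral energy for moving domains}

The function $Z$ below plays the role of $-\Phi$ in Section \ref{sec:OP}.

\begin{proposition}\label{prop:Z}
Let $(\Omega_t)_{t\in\R}$ be a nondecreasing family of open sets. There is a nondecreasing function $Z:\R\to[0,C]$, with $C=C(n,m,\lambda,\Lambda)$, such that
\[
\int_{B_2\setminus\Omega_s}|\nabla u|^2\le\big(Z(t)-Z(s)\big)\int_{B_4}|u|^2
\]
for all $s<t$ and all $u\in\cS(\Omega_t,B_4)$.
\end{proposition}

\begin{proof}
Let $D_t=\Omega_t\cap B_4$. For $f\in L^2(B_4;\R^m)$, let $G_tf\in H^1_0(D_t)$ solve $L(G_tf)=f$ in $D_t$. The operator $G_t$ is compact, self-adjoint, and nonnegative on $L^2(B_4;\R^m)$. By the min-max principle, its $j$-th eigenvalue is at most $Cj^{-2/n}$. Hence $\tr G_t^n\le C$.

\emph{Step 1: eigenfunctions.} Let $s<t$. The function $G_sf$ is the projection of $G_tf$ onto $H^1_0(D_s)$ in the energy inner product, and its gradient vanishes almost everywhere outside $D_s$. Therefore
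\begin{equation}\label{eq:Hadamard}
\langle(G_t-G_s)f,f\rangle=\int|\nabla(G_tf-G_sf)|_A^2\ge\lambda\int_{B_4\setminus\Omega_s}|\nabla G_tf|^2 .
\end{equation}
In particular $G_s\le G_t$. Let $(\mu_j,\phi_j)$ and $(\nu_i,\psi_i)$ be orthonormal eigenpairs of $G_t$ and $G_s$, for the nonzero eigenvalues. By Jensen's inequality,
\[
\langle G_t^{n-1}\psi_i,\psi_i\rangle\ge\langle G_t\psi_i,\psi_i\rangle^{n-1}\ge\nu_i^{n-1}.
\]
Consequently,
\[
\sum_j\mu_j^{n-1}\langle G_s\phi_j,\phi_j\rangle=\sum_{i,j}\mu_j^{n-1}\nu_i\langle\psi_i,\phi_j\rangle^2=\sum_i\nu_i\langle G_t^{n-1}\psi_i,\psi_i\rangle\ge\tr G_s^n .
\]
Together with \eqref{eq:Hadamard} for $f=\phi_j$, this gives
\begin{equation}\label{eq:trace}
\begin{split}
\tr G_t^n-\tr G_s^n&\ge\sum_j\mu_j^{n-1}\langle(G_t-G_s)\phi_j,\phi_j\rangle\\
&\ge\lambda\sum_j\mu_j^{n+1}\int_{B_4\setminus\Omega_s}|\nabla\phi_j|^2 .
\end{split}
\end{equation}

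\emph{Step 2: finite speed of propagation.} Let $L$ now denote the Dirichlet realization on $L^2(D_t)$. Take $\varphi\in C_c^\infty(D_t\cap B_2)$, and set $w(\tau)=\cos(\tau\sqrt L)\varphi\in H^1_0(D_t)$. We claim that $w(\tau)$ vanishes outside $B_{2+\sqrt\Lambda\tau}$ for $\tau\ge0$.

Consider the weight $W=\exp\big(N(|x|-2-\sqrt\Lambda\tau)\big)$ and the energy density $\mathsf e=|\partial_\tau w|^2+|\nabla w|_A^2$. If the initial datum is a finite sum of eigenfunctions, then
\begin{align*}
\frac d{d\tau}\int W\mathsf e&=\int\partial_\tau W\,\mathsf e-2\int A\nabla w:(\partial_\tau w\otimes\nabla W)\\
&\le\int\big(\partial_\tau W+\sqrt\Lambda|\nabla W|\big)\mathsf e=0 .
\end{align*}
By density in $H^1_0(D_t)$, the integral $\int W\mathsf e$ is also nonincreasing for the datum $\varphi$. At $\tau=0$ it is bounded uniformly in $N$. Letting $N\to\infty$ proves the claim.

\emph{Step 3: local solutions.} Let $v=\eta u\in H^1_0(D_t)$, where $\eta\in C_c^\infty(B_4)$, $0\le\eta\le1$, and $\eta=1$ in $B_3$. Set $\tau_0=1/(2\sqrt\Lambda)$. For $|\tau|\le\tau_0$, Step 2 and the equation for $u$ give
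\[
\frac{d^2}{d\tau^2}\langle v,w(\tau)\rangle=-\int A\nabla u:\nabla w(\tau)=0 .
\]
The function $\langle v,w(\tau)\rangle$ is even in $\tau$, so it is constant for $|\tau|\le\tau_0$. As $\varphi$ is arbitrary, $\cos(\tau\sqrt L)v=u$ in $B_2$ for these $\tau$.

We average this identity against a fixed $\varrho\in C_c^\infty(-\tau_0,\tau_0)$ with integral one. Writing $\Psi(\xi)=\int\varrho(\tau)\cos(\tau\xi)\,d\tau$, we get
\[
u=\sum_j\Psi(\mu_j^{-1/2})\langle v,\phi_j\rangle\phi_j\qquad\text{in }B_2,
\]
with convergence in $H^1$. Since $\Psi$ decays faster than any power, $\Psi(\mu_j^{-1/2})^2\le C\mu_j^{n+1}$. The Cauchy--Schwarz inequality gives
\[
\int_{B_2\setminus\Omega_s}|\nabla u|^2\le C\|v\|^2_{L^2}\sum_j\mu_j^{n+1}\int_{B_2\setminus\Omega_s}|\nabla\phi_j|^2 .
\]
By \eqref{eq:trace}, the proposition holds with $Z(t)$ a constant multiple of $\tr G_t^n$.
\end{proof}

\subsection{Rellich estimates}

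\begin{lemma}\label{lem:local}
Let $\Omega=\{x_n>g(x')\}$ with $g$ Lipschitz, let $x_0\in\partial\Omega$, and let $r>0$. There is a measure $\pi$ on $\R$, of mass at most $C(n,m,\lambda,\Lambda)$, with the following property. If $|t|\le r$, $h>0$, and $u\in\cS(\Omega,B_{5r}(x_0))$ for the coefficients $A(\cdot-te_n)$, then
\[
\int_{B_r(x_0)\cap\{x_n<g(x')+h\}}|\nabla u|^2\le\frac{\pi([t-h,t])}{r^2}\int_{B_{5r}(x_0)}|u|^2 .
\]
\end{lemma}

\begin{proof}
We may assume that $x_0=0$ and $r=1$. Apply Proposition \ref{prop:Z} to $\Omega_t=\Omega-te_n$, and let $\pi=dZ$. The function $u(\cdot+te_n)$ belongs to $\cS(\Omega_t,B_4)$ for the coefficients $A$. The region of integration, translated by $-te_n$, lies in $B_2\setminus\Omega_{t-h}$. Finally, $Z(t)-Z(t-h)\le\pi([t-h,t])$.
\end{proof}

By Fubini's theorem and the weak type inequality for the maximal function of a measure,
\begin{equation}\label{eq:max}
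\int_\R\frac{\pi([t-h,t])}h\,dt\le C,\qquad\Big|\Big\{t:\sup_{h>0}\frac{\pi([t-h,t])}h>T\Big\}\Big|\le\frac CT .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:Rellich}]
Cover $\partial\Omega$ by finitely many balls $B_r(x_j)$, with $x_j\in\partial\Omega$ and $5r\le\rho$, such that $\Omega$ is a Lipschitz supergraph in $B_{5r}(x_j)$ in suitable coordinates. For $h\le h_0(\Omega,\rho)$, the layer $\Sigma_h$ is covered by the sets $B_r(x_j)\cap\{x_n<g_j(x')+Ch\}$. Hence $\cR_h\le\sum_j\cR^j_h$, where $\cR_h^j$ is the best constant for the $j$-th piece.

Fix $j$ and $z_0$, and use the coordinates of the $j$-th chart. Lemma \ref{lem:local}, applied to $A_{z_0}$, gives
\[
\cR^j_h(A_{z_0-te_n})\le C\,\frac{\pi([t-Ch,t])}h\qquad\text{for }|t|\le r .
\]
By \eqref{eq:max}, both estimates of the theorem hold for $\cR_h^j$ along every segment of length $2r$ parallel to $e_n$. Fubini's theorem gives them in $B_1$, and we sum over $j$. For $h_0<h\le\rho/2$, Caccioppoli's inequality gives $\cR_h\le C$.

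If $A$ is stationary, then $\E F(A)=\E\fint_{B_1}F(A_z)\,dz$ for every Borel function $F\ge0$. This proves the last assertion.
\end{proof}

\subsection{Absolute continuity of elliptic measure}

\begin{proof}[Proof of Theorem \ref{thm:Dahlberg}]
We proceed in three steps.

\emph{Step 1: a criterion.} Let $U$ be open, and let $\varphi\in C_c^\infty(U)$. For small $h$ we apply \eqref{eq:Riesz} to $\varphi\,(1-\dist(\cdot,\partial\Omega)/h)_+$, which has the same boundary values as $\varphi$. As $h\to0$, this gives
\[
\Big|\int\varphi\,d\hm_A\Big|\le\Lambda\Big(\frac1h\int_{U\cap\Sigma_h}|\nabla G|^2\Big)^{1/2}\Big(\frac1h\int_{\Sigma_h}\varphi^2\Big)^{1/2}+o(1).
\]
Since $\Omega$ is Lipschitz, $\limsup_{h\to0}h^{-1}\int_{\Sigma_h}\varphi^2\le C\int_{\partial\Omega}\varphi^2\,d\sigma$. By duality, $\hm_A$ is absolutely continuous in $U$ with
\begin{equation}\label{eq:crit}
\int_{U\cap\partial\Omega}\Big|\frac{d\hm_A}{d\sigma}\Big|^2d\sigma\le C\liminf_{h\to0}\frac1h\int_{U\cap\Sigma_h}|\nabla G|^2,
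\end{equation}
whenever the right-hand side is finite.

\emph{Step 2: the $L^2$ bound.} Take $U=\R^n$ and $\rho=\frac12\dist(p,\partial\Omega)$. After a cutoff near $p$, the Green function is admissible in the definition of $\cR_h$. By \eqref{eq:crit} and \eqref{eq:CFMS},
\[
\|d\hm_{A_z}/d\sigma\|^2_{L^2}\le C\liminf_{j\to\infty}\cR_{2^{-j}}(A_z).
\]
Theorem \ref{thm:Rellich} and Fatou's lemma give the integral bound. The same argument applies in every unit ball, so $\hm_{A_z}\ll\sigma$ for almost every $z\in\R^n$.

\emph{Step 3: positivity of the density.} Fix $z_0$, and an open piece $\Gamma\subset\partial\Omega$ on which $\partial\Omega$ is a Lipschitz graph in the direction $e_n$. Let $\hm^t$ and $G^t$ correspond to the coefficients $A_{z_0-te_n}$. For $x\in\Gamma$, set
\[
k(x,t)=\liminf_{j\to\infty}\frac{\hm^t(\Delta_{2^{-j}}(x))}{\sigma(\Delta_{2^{-j}}(x))}.
\]
This is a Borel function, and $k(\cdot,t)$ is the density of the absolutely continuous part of $\hm^t$.

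Let $x_1\in\Gamma$ and $t_1\in\R$, let $r$ be small, and write $\Delta=\Delta_r(x_1)$. We apply Lemma \ref{lem:local} to $A_{z_0-t_1e_n}$, and \eqref{eq:max} with $T=C/r$. Together with \eqref{eq:crit} and \eqref{eq:CFMS}, this gives a set of $t\in(t_1-r,t_1+r)$, of measure at least $r$, for which $\hm^t$ is absolutely continuous in $\Delta$ and
\[
\int_\Delta k(\cdot,t)^2\,d\sigma\le Cr^{-3}\int_{B_{5r}(x_1)}(G^t)^2\le Cr^{1-n}\hm^t(\Delta)^2 .
\]
For these $t$, the Cauchy--Schwarz inequality yields
\[
0<\hm^t(\Delta)^2\le\sigma\big(\Delta\cap\{k(\cdot,t)>0\}\big)\,Cr^{1-n}\hm^t(\Delta)^2 .
\]
Hence $\{k>0\}$ has measure at least $cr^n$ in $\Delta\times(t_1-r,t_1+r)$, with $c>0$ independent of $r$.

So $\{k=0\}$ has no point of density in $\Gamma\times\R$, and it is a null set by Lebesgue's theorem. Since $z_0$ was arbitrary, Fubini's theorem shows that, for almost every $z$, the density of $\hm_{A_z}$ is positive $\sigma$-almost everywhere on $\Gamma$. Finitely many such pieces cover $\partial\Omega$. Thus $\sigma\ll\hm_{A_z}$ for almost every $z$.

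The statement for stationary fields follows by averaging over $z$, as in the proof of Theorem \ref{thm:Rellich}.
\end{proof}

\end{document}
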